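\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Jac}{\mathrm{Jac}\,}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\VV}{\mathcal V}
\newcommand{\tM}{\tilde M}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Sharp Volume Bounds for Immortal Ricci Flows}
\author{Claude}
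\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the volume of a super-Ricci flow on a closed manifold from below in terms of the simplicial volume, with no assumption on the curvature of the time slices. For immortal Ricci flows on manifolds which dominate a hyperbolic manifold we find the optimal bound in every dimension $n\ge3$. It is attained exactly when the flow converges to a hyperbolic metric.

In dimension four this proves the conjecture of Fang, Zhang and Zhang on the Gromov--Hitchin--Thorpe inequality for non-singular solutions. It also shows that on a hyperbolic four-manifold every long-time solution of the normalized flow with scalar curvature bounded above converges to the hyperbolic metric.

In all dimensions, Schoen's volume conjecture follows for every metric whose Ricci flow is immortal.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

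\section*{Introduction}

\noindent{\bf A.\ }
Let $M$ be a closed, connected, oriented manifold of dimension $n\ge3$. A Ricci flow $(g_t)$ on $M$ is \emph{immortal} if it exists for all $t\ge0$. Its scalar curvature satisfies $R\ge-\frac n{2t}$. Hence $t^{-n/2}\Vol(M,g_t)$ is non-increasing, and the \emph{asymptotic volume}
$$\VV=\lim_{t\to\infty}t^{-n/2}\,\Vol(M,g_t)$$
exists. For $n=3$, Perelman's work determines $\VV$ from the topology of $M$ \cite{Pe,KL}. This paper asks how far the topology bounds $\VV$ from below when $n\ge4$. The question lies behind two conjectures, due to Schoen and to Fang, Zhang and Zhang, which are recalled in {\bf D} and {\bf E}.

For a single metric there are two classical bounds. Gromov \cite{Gr} bounds the volume in terms of the simplicial volume $\|M\|$. Besson, Courtois and Gallot \cite{BCG2} obtain the optimal bound when $M$ maps with non-zero degree to a hyperbolic manifold. Both use a lower bound on the Ricci curvature, and in dimension $n\ge4$ no scale-invariant bound of this kind is known along the flow.

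\bigskip

\noindent{\bf B.\ }
We get around this with the principle of Sturm \cite{St} that the motion of the metric can take the place of a lower Ricci bound.

\begin{definition}
A smooth family of Riemannian metrics $(g_t)$ is a \emph{super-Ricci flow} if $\partial_tg_t+2\Ric_{g_t}\ge0$.
\end{definition}

By \cite{St}, this is equivalent to dynamic convexity of the entropy, and also to the dynamic Bochner inequality $\Gamma_{2,t}\ge\frac12\partial_t\Gamma_t$. We work with the second form.

Below, $N$ denotes a closed oriented $n$-manifold of constant curvature $-1$, and $f:M\to N$ a smooth map with $d:=|\deg f|\ne0$. We put
$$c_n=\sqrt{\frac{n!}{n+1}},\qquad V_*=\big(2(n-1)\big)^{n/2}\,d\,\Vol(N).$$
If $f$ is a covering, $V_*$ is the asymptotic volume of the flow of the hyperbolic metric.

\begin{theorem}\label{A}
Let $(g_t)_{t\in[0,T)}$ be a super-Ricci flow on $M$. Then for all $t\in(0,T)$
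$$\|M\|\le c_n\,(2t)^{-n/2}\,\Vol(M,g_t).$$
If there is a map $f:M\to N$ as above, then also
$$t^{-n/2}\,\Vol(M,g_t)\ge\Big(\frac{n-1}n\Big)^{n/2}V_*.$$
\end{theorem}

\bigskip

\noindent{\bf C.\ }
Our main result removes the factor $(\frac{n-1}n)^{n/2}$ for Ricci flows and describes the case of equality. Nothing is assumed about curvature, diameter or collapsing.

\begin{theorem}\label{B}
Let $(g_t)$ be an immortal Ricci flow on $M$.
\begin{itemize}
\item[(i)] $\|M\|\le c_n\big(\frac{n-1}{2n}\big)^{n/2}\,\VV$.
\item[(ii)] If there is a map $f:M\to N$ as above, then $\VV\ge V_*$.
\item[(iii)] Equality holds in {\rm(ii)} if and only if $f$ is homotopic to a covering and $g_t/t$ converges smoothly to a metric of constant sectional curvature $-\frac1{2(n-1)}$.
\end{itemize}
\end{theorem}

\bigskip

\noindent{\bf D.\ }
Schoen \cite{Sch} conjectured that a metric on $N$ with $R\ge-n(n-1)$ has at least the volume of the hyperbolic metric.

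\begin{theorem}\label{C}
Let $f:M\to N$ be as above and let $g$ be a metric on $M$ with $R\ge-n(n-1)$.
\begin{itemize}
\item[(i)] If $\Vol(M,g)\le(1-\epsilon)\,d\,\Vol(N)$ with $\epsilon\in(0,1)$, then the Ricci flow of $g$ becomes singular before time $\exp(C\epsilon^{-17})$, where $C$ depends only on $n$.
\item[(ii)] If the Ricci flow of $g$ is immortal, then $\Vol(M,g)\ge d\,\Vol(N)$, with equality only if $g$ is hyperbolic.
\end{itemize}
\end{theorem}

This does not prove Schoen's conjecture in full, since we say nothing about flows after a singular time.

\bigskip

\noindent{\bf E.\ }
Now let $n=4$, and write $\chi$ and $\sigma$ for the Euler characteristic and the signature. Fang, Zhang and Zhang \cite{FZZ} conjectured that
$$2\chi(M)-3|\sigma(M)|\ge\frac1{1295\pi^2}\,\|M\|$$
if $M$ has negative Perelman invariant and carries a non-singular solution of the volume-normalized Ricci flow. Baykur and Ishida \cite{BI} state the conjecture for long-time solutions with bounded scalar curvature. For $\|M\|=0$ the inequality is known \cite{FZZ,ZZ}. We prove the remaining case, with a larger constant and fewer hypotheses.

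\begin{theorem}\label{D}
Let $n=4$ and $\|M\|>0$. Assume that a solution of the volume-normalized Ricci flow on $M$ exists for all positive times and has scalar curvature bounded above.
\begin{itemize}
\item[(i)] $2\chi(M)-3|\sigma(M)|\ge\frac1{8\pi^2}\|M\|$.
\item[(ii)] If there is a map $f:M\to N$ as above, then $2\chi(M)-3|\sigma(M)|\ge2d\,\chi(N)$. In the case of equality, $f$ is homotopic to a covering and the solution converges smoothly to a metric of constant negative curvature.
\end{itemize}
In particular, on a closed oriented hyperbolic four-manifold every such solution converges to a metric of constant negative curvature.
\end{theorem}

\bigskip

\noindent{\bf F.\ }
The proofs follow an equivariant partition of unity on a covering space as it evolves by the heat equation. Its Fisher information $I$ bounds the topology from above (Section 2). The dynamic Bochner inequality gives $I\le\frac n{2t}$ (Section 1), whereas the value on a hyperbolic flow is $\frac{n-1}{2t}$.

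To gain the missing dimension we show that, along a Ricci flow, the partition of unity becomes harmonic on average. A refined form of the Bochner formula then applies (Section 3). In the case of equality, the partition of unity also supplies coordinates, and these force the curvature to be bounded (Section 4).

\bigskip

\noindent{\bf G.\ }
Let us describe the earlier work. Schoen's conjecture is known for $n=3$ by Perelman's results \cite{Pe,KL}, and near the hyperbolic metric by \cite{BCG1}. Bamler \cite{Ba2} decomposed immortal flows of any dimension into a thin part and a thick, asymptotically Einstein part. That result gives no topological lower bound for the volume. For Einstein metrics, Theorem \ref{D}(ii) is due to \cite{BCG2,Sa}, and Theorem \ref{D}(i) holds with the constant $\frac1{81\pi^2}$ by Kotschick \cite{Ko}.

We understand that a proof of Gromov's conjectured inequality $\int R_-^{n/2}\ge a_n\|M\|$ has recently been announced by OpenAI. We have not consulted it and do not use it. With an unspecified $a_n$, it would yield Theorems \ref{B}(i) and \ref{D}(i) with unspecified constants, but none of the sharp statements.

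Several of our tools are borrowed.
\begin{itemize}
\item Section 2 adapts Gromov's smoothing of cocycles \cite{Gr} and the barycenter method \cite{BCG2}.
\item Heat flow contraction on super-Ricci flows goes back to McCann and Topping \cite{MT}. Estimates like Proposition \ref{fisher} appear in \cite{Zh,Ba1}, and the Fisher metric of the heat kernel of a Ricci flow is studied in \cite{CK}.
\item The use of entropy for immortal flows comes from \cite{FIN}.
\item The static model for Section 3 is the sharp gradient estimate for positive harmonic functions \cite{LW}.
\item Section 4 rests on the $\epsilon$-regularity theory of \cite{HN,Ba1}.
\end{itemize}

\bigskip

\emph{Preliminary remarks.}
We write $\Box=\partial_t-\Delta$ and use a dot for the inner product of vectors and tensors. Constants $c,C>0$ depend only on $n$ unless we say otherwise. Throughout, $\kappa=\frac{n-1}2$.

\section{Heat Flow on Covering Spaces}

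In this section $(g_t)_{t\in[t_0,T)}$ is a super-Ricci flow on $M$, and $\tM\to M$ is a connected regular covering with deck group $\Pi$. A tensor field on $\tM\times[t_0,T)$ is called \emph{tame} if it and each of its derivatives are bounded on compact time intervals.

\subsection{Evolving Partitions of Unity}

\begin{lemma}
There is a positive solution $u$ of $\Box u=0$ on $\tM\times[t_0,T)$ such that $d\log u$ is tame and the translates $u_\gamma=u\circ\gamma^{-1}$ satisfy $\sum_{\gamma\in\Pi}u_\gamma=1$.
\end{lemma}

\begin{proof}
On compact time intervals $\tM$ has uniformly bounded geometry. Choose a smooth function $\varrho$ which differs by a bounded amount from the $g_{t_0}$-distance to a point, and whose derivatives of all positive orders are bounded. For $\Lambda$ larger than the exponential growth rate of $\tM$, put
$$u_0=e^{-\Lambda\varrho}\Big/\sum_\gamma e^{-\Lambda\varrho\circ\gamma^{-1}},$$
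and let $u$ be the bounded solution with initial value $u_0$.

Fix a compact time interval; in this proof the constants may depend on it and on the flow. We have $|\nabla^ku_0|\le C_ku_0$. So $e^{\pm C(t-t_0)}u_0$ are upper and lower barriers for $u$, and the Schauder estimates give $|\nabla^ku|\le C_ku$. The sum of the translates is a bounded solution with initial value $1$, so it equals $1$.
\end{proof}

Fix such a function $u$ and put $\varphi=\log u$ and $w=|\nabla\varphi|^2$. For a tame tensor field $h$ on $\tM$ define
$$\av h=\sum_{\gamma\in\Pi}\gamma_*(u\,h).$$
The series converges locally uniformly together with its derivatives. It is $\Pi$-invariant, so we regard it as a tensor field on $M$. At each point it is an average with respect to the probability vector $(u_\gamma)_\gamma$.

\begin{definition}
The \emph{Fisher tensor} and the \emph{Fisher information} are
$$G=\av{d\varphi\otimes d\varphi},\qquad I=\mathrm{tr}\,G=\av w.$$
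\end{definition}

Differentiating $\sum u_\gamma=1$ once and twice gives
\begin{equation}\label{mean}
\av{d\varphi}=0,\qquad\av{\nabla^2\varphi}=-G.
\end{equation}

\subsection{The Dynamic Bochner Formula}

Put $\LL=\Box-2\nabla\varphi\cdot\nabla$. Then $\Box(uh)=u\,\LL h$, and so
\begin{equation}\label{commute}
\Box\av h=\av{\LL h}
\end{equation}
for tame functions $h$. From $\partial_t\varphi=\Delta\varphi+w$ and Bochner's formula we get
\begin{equation}\label{bochner}
\LL w=-2|\nabla^2\varphi|^2-(\partial_tg+2\Ric)(\nabla\varphi,\nabla\varphi)\le-2|\nabla^2\varphi|^2.
\end{equation}
This is the dynamic Bochner inequality of \cite{St}, applied to $\varphi$. It holds in the same way for every positive solution of the heat equation.

\begin{proposition}\label{fisher}
For $t>t_0$ and $p\ge1$,
$$I\le\frac n{2(t-t_0)},\qquad\av{w^p}\le\frac{C(n,p)}{(t-t_0)^p}.$$
\end{proposition}

\begin{proof}
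By \eqref{mean}--\eqref{bochner} and Jensen's inequality,
$$\Box I\le-2\av{|\nabla^2\varphi|^2}\le-2|G|^2\le-\tfrac2nI^2.$$
The first bound follows from the maximum principle on $M$.

For a non-empty set $S\subset\Pi$ put $U=\sum_{\gamma\in S}u_\gamma$. This function solves the heat equation, takes values in $(0,1]$, and $d\log U$ is tame. By \eqref{bochner} for $U$, the function
$$(t-t_0)\frac{|\nabla U|^2}U+U\log U$$
is a subsolution of the heat equation. It is bounded on compact time intervals and initially non-positive. Hence
$$(t-t_0)\,|\nabla U|^2\le U^2\log(1/U).$$

Now fix $(x,t)$, a unit vector $v$ at $x$ and a number $\lambda>0$. Take $S=\{\gamma:\partial_v\log u_\gamma\ge\lambda\}$, if this set is non-empty. At $(x,t)$ we have $\lambda U\le\partial_vU$, and therefore $U\le e^{-(t-t_0)\lambda^2}$. Applying this tail bound to the vectors $\pm e_i$ of an orthonormal basis gives the moment bounds.
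\end{proof}

\section{Lower Bounds from Topology}

Here the time is fixed, and determinants are taken in orthonormal frames. Note that $\sqrt{\det G}\le(I/n)^{n/2}$, and that $\int_MI^{n/2}d\vol$ does not change when the metric is multiplied by a constant.

\subsection{Simplicial Volume}

\begin{proposition}\label{simplicial}
If $\tM$ is the universal covering, then
$$\|M\|\le c_n\int_M\sqrt{\det G}\;d\vol\le c_n\,n^{-n/2}\int_MI^{n/2}\,d\vol.$$
\end{proposition}

\begin{proof}
Assume $\|M\|>0$ and let $\epsilon>0$. By Gromov's duality and mapping theorems \cite{Gr}, there is an alternating $\Pi$-invariant cocycle $b:\Pi^{n+1}\to\mathbb R$ with $|b|\le(1+\epsilon)/\|M\|$ whose class takes the value $1$ on $[M]$. The form
$$\omega=\sum_{\gamma_0,\dots,\gamma_n}b(\gamma_0,\dots,\gamma_n)\,u_{\gamma_0}\,du_{\gamma_1}\wedge\dots\wedge du_{\gamma_n}$$
descends to $M$.

We claim that $\int_M\omega=1$. If $(u_\gamma)$ is replaced by an equivariant partition of unity with compact supports, then $\omega$ is the pull-back of the Whitney form of $b$ under the nerve map, and the claim holds. Along the linear homotopy between the two partitions, the same formula defines a form on $M\times[0,1]$. This form is closed, because $b$ is a cocycle and $\sum du_\gamma=0$. The claim follows from Stokes' theorem.

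Fix $x\in\tM$. Let $\gamma_0,\dots,\gamma_n$ be independent random elements of $\Pi$ with law $(u_\gamma(x))_\gamma$. Let $X$ be the square matrix of size $n+1$ whose rows are $(1,\nabla\log u_{\gamma_j}(x))$. Since $b$ is alternating, expansion along the first column shows that the density of $\omega$ at $x$ is the expectation of
$$\frac1{n+1}\,b(\gamma_0,\dots,\gamma_n)\det X.$$
By \eqref{mean}, each row has the second moment matrix $\mathrm{diag}(1,G)$. So $(\det X)^2$ has expectation $(n+1)!\det G$. The Cauchy--Schwarz inequality gives $|\omega|\le c_n\sup|b|\,\sqrt{\det G}$. Integrate and let $\epsilon\to0$.
\end{proof}

\subsection{Barycenters}

Given $f:M\to N$, let $\tM$ be the covering associated with $\ker f_*$. Then $\Pi=f_*\pi_1(M)$ acts freely on $\mathbb H^n$.

We need the following algebraic fact from \cite[Appendix B]{BCG2}. For $n\ge3$ and positive definite symmetric matrices $H$ of trace $1$,
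\begin{equation}\label{alg}
j(H):=\Big(\frac{n-1}{\sqrt n}\Big)^n\frac{\sqrt{\det H}}{\det(\Id-H)}\le1,
\end{equation}
and $j(H_k)\to1$ only if $H_k\to\frac1n\Id$.

\begin{proposition}\label{bary}
There are a smooth $\Pi$-equivariant map $F:\tM\to\mathbb H^n$ and an equivariant field $H$ of positive definite endomorphisms of trace $1$ along $F$ with the following properties.
\begin{itemize}
\item[(i)] The function $J=(n-1)^n|\Jac F|$ satisfies
$$J\le j(H)\sqrt{n^n\det G}\le I^{n/2},\qquad\int_MJ\,d\vol\ge\kappa^{n/2}V_*.$$
\item[(ii)] On the set $\{H<\frac34\Id\}$, both $F$ and the largest eigenvalue of $H$ have local Lipschitz constant at most $C\sqrt I$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $m$ be the visual probability measure of some point of $\mathbb H^n$, and put $m_x=\sum_\gamma u_\gamma(x)\,\gamma_*m$. Denote by $B_\xi$ the Busemann function of $\xi\in\partial\mathbb H^n$. It satisfies $|dB_\xi|=1$ and $\nabla^2B_\xi=\Id-dB_\xi\otimes dB_\xi$.

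Since $m_x$ has a positive density, there is a unique point $F(x)$ at which $\int dB_\xi\,dm_x(\xi)=0$, and it depends smoothly and equivariantly on $x$ \cite{BCG2}. Put $H=\int dB_\xi\otimes dB_\xi\,dm_x(\xi)$, evaluated at $F(x)$. Differentiating the defining equation gives
$$(\Id-H)\,dF(v)=-\sum_\gamma\partial_vu_\gamma\int\nabla B_\xi\,d\gamma_*m(\xi).$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{dF}
\big|(\Id-H)\,dF(v)\cdot z\big|\le G(v,v)^{1/2}\,(Hz\cdot z)^{1/2}
\end{equation}
for all tangent vectors $v$ and $z$. Hence $\det(\Id-H)\,|\Jac F|\le\sqrt{\det G\det H}$, and \eqref{alg} gives the pointwise bounds in (i).

The map $M\to N$ induced by $F$ is homotopic to $f$ along geodesics. Thus
$$\int_MJ\,d\vol\ge(n-1)^n\,d\,\Vol(N)=\kappa^{n/2}V_*.$$

If $H<\frac34\Id$, then \eqref{dF} gives $|dF|\le4\sqrt I$. The bound for $H$ follows by differentiating its definition, since $\sum_\gamma|\nabla u_\gamma|\le\sqrt I$.
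\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Insert $I\le\frac n{2t}$ into Propositions \ref{simplicial} and \ref{bary}(i).
\end{proof}

\section{The Sharp Estimate for Ricci Flows}

\subsection{The Rescaled Flow}

Let $(g_t)_{t\in[t_0,T)}$ be a Ricci flow with $t_0\ge0$ and $R\ge-\frac n{2t}$. The latter condition is automatic if $t_0=0$. If $t_0>0$, it suffices that it holds initially.

From now on we use the time variable $\tau=\log t$, and all geometric quantities refer to the metric $g=g_t/t$. Accordingly $\Box=\partial_\tau-\Delta$, so that still $\Box u=0$ and \eqref{commute} holds. Put
$$D=\Ric+\tfrac12g,\qquad y=\mathrm{tr}\,D=R+\tfrac n2\ge0,\qquad V(\tau)=\Vol(M,g).$$
The standard evolution equations become
\begin{equation}\label{evol}
\partial_\tau g=-2D,\qquad\partial_\tau\,d\vol=-y\,d\vol,\qquad\Box y=2|D|^2-y.
\end{equation}

Put $Q=\nabla^2u/u=\nabla^2\varphi+d\varphi\otimes d\varphi$ and $\psi=\mathrm{tr}\,Q=\Delta\varphi+w$. Along a Ricci flow one has $\partial_t\Delta=2\Ric\cdot\nabla^2$. Together with \eqref{bochner} this yields, after rescaling,
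\begin{equation}\label{wpsi}
\LL w=w-2|\nabla^2\varphi|^2,\qquad\LL\psi=2\,D\cdot Q.
\end{equation}
We only consider times $t\ge2t_0$. For these, Proposition \ref{fisher} gives
\begin{equation}\label{moments}
I\le n,\qquad\av{w^4}\le C.
\end{equation}

\subsection{Averages over Long Time Intervals}

Fix an interval $[a,b]$ of such times $\tau$, with
\begin{equation}\label{window}
L:=b-a\ge1,\qquad V(a)\le e\,V(b).
\end{equation}
For $\tau\le b$, let $\mu_\tau=\rho\,\vol$ solve the conjugate heat equation $\partial_\tau\rho=-\Delta\rho+y\rho$ on $M$, with $\rho=1/V(b)$ at time $b$. These are probability measures, and
\begin{equation}\label{conj}
\frac d{d\tau}\int h\,d\mu_\tau=\int\Box h\,d\mu_\tau
\end{equation}
for smooth functions $h$ on $M$. Since $y\ge0$, the maximum principle gives $\rho\le1/V(b)$. Thus for $\tau\in[a,b]$
\begin{equation}\label{rest}
\vol-V(b)\,\mu_\tau\ \text{ is a non-negative measure of mass at most }V(a)-V(b).
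\end{equation}

Let $\zeta$ be the symmetric tent function with support $[a,b]$ and integral $1$. It satisfies $\zeta\le2/L$ and $|\zeta'|\le4/L^2$. For functions $h$ on $\tM$ define
$$\E[h]=\int_a^b\zeta(\tau)\int_M\av h\,d\mu_\tau\,d\tau.$$
This is the expectation with respect to a probability measure. We apply it to functions on $M$ by lifting them, in which case $\av h=h$.

Put $Z=\nabla\log\rho$. For tame functions $h$ and tame vector fields $Y$, integration by parts in time and in space gives
\begin{gather}
\big|\E[\LL h]\big|\le\frac4{L^2}\int_a^b\!\!\int_M\av{|h|}\,d\mu_\tau\,d\tau,\label{time}\\
\E\big[\dv Y+Y\cdot\nabla\varphi+Y\cdot Z\big]=0.\label{space}
\end{gather}
Finally, define
$$A=-\frac1{n-1}\big(w\,g-d\varphi\otimes d\varphi\big).$$
On hyperbolic space, this is the Hessian of $\varphi$ when $u$ is a Poisson kernel.

\begin{proposition}\label{main}
Under \eqref{window}, with $\theta=L^{-1/16}$,
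\begin{gather}
\E\big[(w-\kappa)_+\big]\le C\theta,\label{sharp}\\
\E\big[|\nabla^2\varphi-A|^2\big]\le C\theta+\E\big[(\kappa-w)_+\big].\label{hess}
\end{gather}
Moreover, $\E[|D|^2]\le C/L$.
\end{proposition}

\begin{proof}
(i) \emph{The flow is almost Einstein on average.} We have
$$\frac d{d\tau}\int\log\rho\,d\mu_\tau=\int\big(y+|Z|^2\big)\,d\mu_\tau.$$
The entropy $\int\log\rho\,d\mu_\tau$ equals $-\log V(b)$ at time $b$. By Jensen's inequality it is at least $-\log V(a)$ at time $a$. Hence
$$\int_a^b\!\!\int\big(y+|Z|^2\big)\,d\mu_\tau\,d\tau\le1.$$
Now multiply \eqref{conj} for $h=y$ by $\zeta$, integrate, and use \eqref{evol}. This gives
\begin{equation}\label{small}
\E\big[|D|^2\big]+\E\big[|Z|^2\big]\le C/L.
\end{equation}

Next, $\Box I=I-2\av{|\nabla^2\varphi|^2}$ and $0\le I\le n$. Together with \eqref{moments} this shows that
\begin{equation}\label{L2}
\int_{\tau_1}^{\tau_2}\!\!\int\av{|\nabla^2\varphi|^2+|Q|^2}\,d\mu_\tau\,d\tau\le C(1+\tau_2-\tau_1)
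\end{equation}
for all admissible times $\tau_1\le\tau_2\le b$. In particular, $\E[|Q|^2]+\E[\psi^2]\le C$.

\medskip

(ii) \emph{The function $u$ is almost harmonic on average.} Let $\Theta(s)=\sqrt{1+s^2}$, so that $|\Theta'|\le1$ and $0<\Theta''\le1$. By \eqref{wpsi},
$$\LL\,\Theta(\psi)=2\,\Theta'(\psi)\,D\cdot Q-\Theta''(\psi)|\nabla\psi|^2.$$
By \eqref{time} and \eqref{L2}, the left side has expectation $O(1/L)$. So \eqref{small} gives
$$\E\big[\Theta''(\psi)|\nabla\psi|^2\big]\le CL^{-1/2}.$$

Apply \eqref{space} to $Y=\Theta'(\psi)\nabla\varphi$. Since $\Delta\varphi+w=\psi$, we obtain
$$\E\Big[\frac{\psi^2}{\Theta(\psi)}\Big]=-\E\big[\Theta''(\psi)\,\nabla\psi\cdot\nabla\varphi\big]-\E\big[\Theta'(\psi)\,\nabla\varphi\cdot Z\big]\le CL^{-1/4}.$$
As $\E[\Theta(\psi)]\le C$, the Cauchy--Schwarz inequality yields $\E[|\psi|]\le CL^{-1/8}$. Using it twice more, together with \eqref{moments}, we get
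\begin{equation}\label{harm}
\E\big[w|\psi|\big]\le\E\big[|\psi|\big]^{1/2}\,\E\big[w^4\big]^{1/4}\,\E\big[\psi^2\big]^{1/4}\le C\theta.
\end{equation}

\medskip

(iii) \emph{The refined Bochner formula.} We have $|A|^2=w^2/(n-1)$. From $\Delta\varphi=\psi-w$ and $\nabla^2\varphi(\nabla\varphi,\nabla\varphi)=\frac12\nabla w\cdot\nabla\varphi$ we also find
$$A\cdot\nabla^2\varphi=\frac{w^2-w\psi+\frac12\nabla w\cdot\nabla\varphi}{n-1}.$$
Expanding $|\nabla^2\varphi-A|^2$ therefore turns the first equation of \eqref{wpsi} into
$$\LL w=-\frac{w(w-\kappa)}\kappa-2|\nabla^2\varphi-A|^2+\frac{2w\psi-\nabla w\cdot\nabla\varphi}\kappa.$$

Let $\Phi$ be smooth and convex, with $\Phi(0)=0$ and $0\le\Phi'\le1$. Then $\LL\Phi(w)\le\Phi'(w)\LL w$, that is,
$$\Phi'(w)\Big(\frac{w(w-\kappa)}\kappa+2|\nabla^2\varphi-A|^2\Big)\le-\LL\Phi(w)+\frac{2w|\psi|-\nabla\Phi(w)\cdot\nabla\varphi}\kappa.$$
We estimate the expectation of the right side. The first term contributes $O(1/L)$ by \eqref{time}, and the second $O(\theta)$ by \eqref{harm}. For the third, \eqref{space} with $Y=\Phi(w)\nabla\varphi$ gives
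$$-\E\big[\nabla\Phi(w)\cdot\nabla\varphi\big]=\E\big[\Phi(w)(\psi+\nabla\varphi\cdot Z)\big]\le\E\big[w|\psi|\big]+\E\big[w^3\big]^{1/2}\E\big[|Z|^2\big]^{1/2}\le C\theta.$$
Hence, with $C$ independent of $\Phi$,
$$\E\Big[\Phi'(w)\Big(\frac{w(w-\kappa)}\kappa+2|\nabla^2\varphi-A|^2\Big)\Big]\le C\theta.$$
Letting $\Phi'$ increase to the indicator function of $(\kappa,\infty)$ proves \eqref{sharp}. The choice $\Phi(w)=w$ proves \eqref{hess}.
\end{proof}

\begin{corollary}\label{slice}
Under \eqref{window} there is a time $\tau\in[a,b]$ at which
$$\int_MI^{n/2}\,d\vol\le\big(\kappa^{n/2}+CL^{-1/16}\big)V(b)+C\big(V(a)-V(b)\big).$$
\end{corollary}

\begin{proof}
Jensen's inequality gives $(I-\kappa)_+\le\av{(w-\kappa)_+}$. By \eqref{sharp}, there is a time at which $\int(I-\kappa)_+\,d\mu_\tau\le C\theta$. Now use $I\le n$ and \eqref{rest}.
\end{proof}

\subsection{The Volume Inequalities}

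\begin{proof}[Proof of Theorem \ref{B}(i),(ii)]
Take $t_0=0$. We claim that for any regular covering
$$\inf_\tau\int_MI^{n/2}\,d\vol\le\kappa^{n/2}\,\VV.$$
If $\VV=0$, this follows from $I\le n$. If $\VV>0$, the intervals $[k,2k]$ satisfy \eqref{window} for large $k$. Then we apply Corollary \ref{slice} and let $k\to\infty$. Propositions \ref{simplicial} and \ref{bary}(i) now give (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(i)]
Start the flow from $g$ at time $t_0=\frac1{2(n-1)}$. Then $R\ge-\frac n{2t}$ and $V\le(1-\epsilon)V_*$ as long as the flow exists. For $t\ge2t_0$, Proposition \ref{bary}(i) and $I\le n$ give $V\ge cV_*$.

Suppose the flow exists on $k$ consecutive $\tau$-intervals of length $L\ge1$, beginning at $\log(2t_0)$. On one of them, $\log V$ drops by at most $C/k$. If $k\ge C$, this interval satisfies \eqref{window}. Corollary \ref{slice} and Proposition \ref{bary}(i) then imply
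$$V_*\le\big(1+CL^{-1/16}+C/k\big)(1-\epsilon)V_*.$$
This is false when $L$ and $k$ are suitable multiples of $\epsilon^{-16}$ and $\epsilon^{-1}$.
\end{proof}

\section{The Case of Equality}

In this section $(g_t)$ is an immortal Ricci flow with $t_0=0$, and $\tM$ is the covering associated with $f:M\to N$.

\subsection{Nash Entropy}

Given a time $\tau$, rescale the original flow parabolically so that $t=e^\tau$ becomes $t=1$. On $[\frac34,1]$ the rescaled flow has $R\ge-n$. Its metrics agree, up to bounded constant factors, with the metrics $g$ of Section 3.

For $x\in\tM$ and $s\in(0,\frac14]$, let $\nu_s=K\,\vol$ be the conjugate heat kernel measure on $\tM$, based at $(x,1)$ and taken at time $1-s$. The \emph{Nash entropy} is
$$\NN_x(s)=-\int\log K\,d\nu_s-\frac n2\log(4\pi s)-\frac n2.$$
It is $\Pi$-invariant in $x$ and non-increasing in $s$, and it satisfies \cite{HN,Ba1}
\begin{equation}\label{nash}
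\NN_x(0+)=0,\qquad\NN_x'(s)=\int\big(R+|\nabla\log K|^2\big)\,d\nu_s-\frac n{2s}.
\end{equation}
We use three results of Bamler \cite[Theorems 5.9, 10.2, 6.1]{Ba1}. They hold for $r\le\frac12$, with a dimensional constant $\epsilon_n>0$.
\begin{itemize}
\item[(N1)] The function $x\mapsto\NN_x(r^2)$ is $C/r$-Lipschitz at time $1$.
\item[(N2)] If $\NN_x(r^2)\ge-\epsilon_n$, then $|\Rm|\le(\epsilon_nr)^{-2}$ on $B(x,\epsilon_nr)\times[1-(\epsilon_nr)^2,1]$.
\item[(N3)] If $R\le r^{-2}$ on $B(x,r)$ at time $1$, then $\vol\,B(x,r)\ge c\,e^{\NN_x(r^2)}r^n$.
\end{itemize}
These results are stated for closed manifolds, but they apply to $\tM$. Indeed, $\Pi$ is residually finite, so $\tM$ is a limit of closed coverings of $M$. The Nash entropies of these coverings converge, by the Gaussian bounds for flows of bounded geometry \cite{CTY}. The same bounds justify \eqref{nash} and the integrations by parts below.

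For a non-negative function $q$ of $(x,\tau)\in M\times\mathbb R$ define
\begin{gather*}
\alpha(s)=\int q\big(\cdot,\tau+\log(1-s)\big)\,d\nu_s,\qquad\beta(s)=\int_0^s\alpha(s')\,ds',\\
\RR_r[q](x,\tau)=\int_0^{r^2}\Big(\sqrt{\beta(s)}+\sqrt{s\,\alpha(s)}\Big)\frac{ds}s.
\end{gather*}
The functional $\RR_r$ is monotone and subadditive in $q$, and $\RR_r[1]=4r$.

\begin{lemma}\label{entropy}
Let $q=\av{|Q|^2}$. If $G\ge\frac\kappa{2n}g$ at $(x,\tau)$, then for $r\le\frac12$
$$\NN_x(r^2)\ge-Cr^2-C\,\RR_r[q](x,\tau).$$
\end{lemma}

\begin{proof}
(i) \emph{Coordinates.} Choose an orthonormal basis at $x$. Let $b_i(\gamma)=\partial_i\log u_\gamma(x,\tau)$ if $|\nabla\log u_\gamma|^2(x,\tau)\le\Lambda$, and $b_i(\gamma)=0$ otherwise. By \eqref{moments}, at $(x,\tau)$
$$\sum_\gamma b_i(\gamma)\,\partial_ju_\gamma=G_{ij}+O(1/\Lambda).$$
For a large dimensional constant $\Lambda$, this matrix has a bounded inverse.

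Taking linear combinations and subtracting constants, we obtain solutions $h_1,\dots,h_n$ of the heat equation which vanish at $(x,1)$ and have orthonormal gradients there. Each has the form $\sum_\gamma b(\gamma)u_\gamma$ with $|b|\le C$. Hence on $\tM\times[\frac34,1]$
$$|h_i|+|\nabla h_i|\le C,\qquad|\nabla^2h_i|^2\le Cq.$$

\medskip

(ii) \emph{Moments.} The functions $P_{ij}=\nabla h_i\cdot\nabla h_j-\delta_{ij}$ are bounded and vanish at $(x,1)$. They satisfy $\Box P_{ij}=-2\nabla^2h_i\cdot\nabla^2h_j$ and $|\nabla P_{ij}|^2\le Cq$. Thus $|\Box P_{ij}^2|\le Cq$, and integration against $\nu$ gives
$$\int P_{ij}^2\,d\nu_s\le C\beta(s).$$
In the same way, $\Box h_i^2=-2|\nabla h_i|^2$ and $\Box h_i^4=-12h_i^2|\nabla h_i|^2$ give
$$\int h_i^2\,d\nu_s\le2s\big(1+C\sqrt{\beta(s)}\big),\qquad\int h_i^4\,d\nu_s\le Cs^2.$$

\medskip

(iii) \emph{A test field.} For $Y=\sum_ih_i\nabla h_i$ it follows that
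\begin{align*}
\int|Y|^2\,d\nu_s&=\int\Big(\sum_ih_i^2+\sum_{i,j}h_ih_jP_{ij}\Big)d\nu_s\le2ns\big(1+C\sqrt\beta\big),\\
\int\dv Y\,d\nu_s&=n+\int\sum_i\big(P_{ii}+h_i\Delta h_i\big)\,d\nu_s\ge n-C\sqrt\beta-C\sqrt{s\alpha}.
\end{align*}
Expanding $\int|\nabla\log K+\frac1{2s}Y|^2d\nu_s\ge0$ and integrating by parts, we obtain
$$\int|\nabla\log K|^2\,d\nu_s\ge\frac1s\int\dv Y\,d\nu_s-\frac1{4s^2}\int|Y|^2\,d\nu_s\ge\frac n{2s}-\frac Cs\big(\sqrt\beta+\sqrt{s\alpha}\big).$$
Insert this and $R\ge-n$ into \eqref{nash}, and integrate.
\end{proof}

\subsection{Convergence of the Flow}

\begin{proof}[Proof of Theorem \ref{B}(iii)]
If $f$ is homotopic to a covering and the flow converges as stated, then $\VV=V_*$ by Mostow rigidity. Conversely, assume $\VV=V_*$. We use Section 3 with $[a,b]=[k,2k]$ and let $k\to\infty$. Note that $V(a)$ and $V(b)$ both tend to $V_*$.

\medskip

(i) \emph{Equality in the pointwise bounds.} Proposition \ref{bary}(i) and \eqref{rest} give $\E[J]\ge\kappa^{n/2}-o(1)$. On the other hand,
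$$J\le j(H)\sqrt{n^n\det G}\le I^{n/2}\le C,\qquad\E[(I-\kappa)_+]\to0.$$
Thus $I\to\kappa$, $n^n\det G\to\kappa^n$ and $j(H)\to1$ in probability. Consequently
\begin{equation}\label{prob}
G-\frac\kappa ng\to0,\qquad H-\frac1n\Id\to0\qquad\text{in probability.}
\end{equation}

Moreover, $\E[(\kappa-w)_+]=\kappa-\E[I]+\E[(w-\kappa)_+]\to0$. By \eqref{hess}, the function $q'=2\av{|\nabla^2\varphi-A|^2}$ satisfies $\E[q']\to0$. Also $\av{|Q|^2}\le C+q'$ by \eqref{moments}.

\medskip

(ii) \emph{Most points have small entropy.} Let $\alpha$ now be formed with $q'$. The reproduction formula for the conjugate heat kernel gives
$$\int_M\alpha(s)\,d\mu_\tau=\int_Mq'\,d\mu_{\tau+\log(1-s)}.$$
A time shift of size at most $1$ changes $\zeta$ by at most $4/L^2$. So \eqref{L2} implies $\E[\alpha(s)]\le\E[q']+C/L$ for all $s\le\frac14$. By Jensen's inequality, $\E\big[\RR_r[q']\big]\to0$ for each $r\le\frac12$.

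At a point where $G\ge\frac\kappa{2n}g$ and $\RR_r[q']\le r$, Lemma \ref{entropy} gives $\NN_x(r^2)\ge-Cr$. Fix $r\le\frac12$ with $Cr\le\epsilon_n/2$. By \eqref{prob}, \eqref{rest} and $\E[|D|^2]\to0$, we can choose times $\tau_k\in[k,2k]$ with two properties. First, the complement of
$$\mathcal G_k=\Big\{x\in M:\ \NN_x(r^2)\ge-\tfrac12\epsilon_n,\ \ H\le\tfrac25\Id\Big\}$$
has volume tending to $0$. Second, $\int|D|^2\,d\mu_{\tau_k}\to0$.

\medskip

(iii) \emph{All points have small entropy.} At time $\tau_k$ consider the closed set
$$\Omega_k=\Big\{x\in M:\ \NN_x(r^2)\ge-\epsilon_n,\ \ H\le\tfrac12\Id\Big\}.$$
It contains $\mathcal G_k$, so it is non-empty for large $k$.

Let $x\in\Omega_k$ and let $\tilde x$ be a lift. By Proposition \ref{bary}(ii), there is a ball of dimensional radius about $\tilde x$ on which $H<\frac34\Id$ and $F$ is $C$-Lipschitz. Every $\gamma\ne1$ in $\Pi$ moves $F(\tilde x)$ by at least the systole of $N$. Therefore a ball about $\tilde x$, of radius depending only on $N$, embeds in $M$. Together with (N2) and (N3) this gives a radius $r_1>0$, depending only on $N$, such that
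\begin{equation}\label{noncoll}
\vol\,B(x,r')\ge c\,(r')^n\qquad\text{for all }x\in\Omega_k,\ r'\le r_1.
\end{equation}

Fix a small $r'$. For large $k$, every ball $B(x,r')$ with $x\in\Omega_k$ meets $\mathcal G_k$, by \eqref{noncoll}. If $r'$ was chosen small enough, (N1) and Proposition \ref{bary}(ii) show that both inequalities defining $\Omega_k$ are strict at $x$. So $\Omega_k$ is open, and hence $\Omega_k=M$.

\medskip

(iv) \emph{Passage to the limit.} By (N2) and Shi's estimates, the metrics $g(\tau_k)$ have uniformly bounded curvature and derivatives of curvature. By \eqref{noncoll} and the bound on the total volume, their injectivity radii are bounded below and their diameters are bounded above. After pulling back by diffeomorphisms, a subsequence converges smoothly to a metric $g_\infty$ on $M$ of volume $V_*$.

Since $\int|D|^2d\mu_{\tau_k}\to0$ and $D$ is now bounded, \eqref{rest} shows that $\Ric_{g_\infty}=-\frac12g_\infty$. Thus $g_\infty/(2(n-1))$ has Ricci curvature $-(n-1)$ and volume $d\,\Vol(N)$. The rigidity theorem of \cite{BCG2} states that such a metric is hyperbolic and that $f$ is homotopic to a covering.

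Closed hyperbolic manifolds of dimension $n\ge3$ are stable \cite{Ye}: the volume-normalized Ricci flow of any sufficiently close metric converges smoothly to a metric of constant curvature. Apply this at a time $\tau_k$ with $k$ large. Since $V(\tau)\to V_*$, the metrics $g_t/t$ converge as well, and the limit has sectional curvature $-\frac1{2(n-1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(ii)]
The inequality follows from part (i). In the case of equality, start the flow at $t_0=\frac1{2(n-1)}$. Then $V$ is non-increasing, begins at $V_*$, and has limit $\VV\ge V_*$. So it is constant, and \eqref{evol} gives $y=0$ and then $D=0$. Hence $g_t/t$ is constant, and $g$ is hyperbolic by Theorem \ref{B}(iii).
\end{proof}

\section{Flows in Dimension Four}

\begin{proof}[Proof of Theorem \ref{D}]
Let $(g_t)_{t\in[0,T)}$ be the unnormalized flow which corresponds to the given solution. We may assume that the latter has unit volume. Its metric is then $\Vol(M,g_t)^{-1/2}g_t$, and its time parameter is $\int_0^t\Vol(M,g_{t'})^{-1/2}\,dt'$.

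Theorem \ref{A} gives $\Vol(M,g_t)\ge c\,\|M\|\,t^2$. Since the normalized time is unbounded, it follows that $T=\infty$ and $\VV>0$. The upper bound on the normalized scalar curvature therefore means that $y$ is bounded for $\tau\ge0$.

By \eqref{evol},
$$\int_0^\infty\!\!\int y\,d\vol\,d\tau\le V(0),\qquad\frac d{d\tau}\int y\,d\vol=\int\big(2|D|^2-y-y^2\big)\,d\vol.$$
As $y$ is bounded, we conclude that $\int_0^\infty\int|D|^2\,d\vol\,d\tau<\infty$. Choose times $\tau_k\to\infty$ with $\int|D|^2d\vol\to0$. Along these, the trace-free Ricci tensor $\Ric^\circ$ tends to $0$ in $L^2$, and $\int R^2\,d\vol\to4\VV$. The Gauss--Bonnet and signature formulas give
$$2\chi(M)\pm3\sigma(M)=\frac1{4\pi^2}\int_M\Big(2|W^\pm|^2+\frac{R^2}{24}-\frac{|\Ric^\circ|^2}2\Big)\,d\vol.$$
In the limit we obtain
\begin{equation}\label{HT}
2\chi(M)-3|\sigma(M)|\ge\frac\VV{24\pi^2}.
\end{equation}

(i) Theorem \ref{B}(i) gives $\|M\|\le\sqrt{24/5}\,(3/8)^2\,\VV\le\frac13\VV$. Insert this into \eqref{HT}.

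(ii) We have $\Vol(N)=\frac{4\pi^2}3\chi(N)$, so that $V_*=48\pi^2\,d\,\chi(N)$. The inequality follows from \eqref{HT} and Theorem \ref{B}(ii). Equality forces $\VV=V_*$, and then Theorem \ref{B}(iii) applies.

For the last assertion take $M=N$ and $f=\mathrm{id}$. Then $\|M\|>0$ and $\sigma(M)=0$, so equality holds in (ii).
\end{proof}

\begin{remark*}
The upper bound on the scalar curvature is used only to prove \eqref{HT}. We do not know whether \eqref{HT} holds for every immortal Ricci flow on a closed four-manifold.
\end{remark*}

\begin{thebibliography}{BCG2}

\bibitem[Ba1]{Ba1} \textsc{R.H.Bamler}, Entropy and heat kernel bounds on a Ricci flow background, arXiv:2008.07093

\bibitem[Ba2]{Ba2} \textsc{R.H.Bamler}, Structure theory of non-collapsed limits of Ricci flows, arXiv:2009.03243

\bibitem[BI]{BI} \textsc{R.\.I.Baykur, M.Ishida}, Families of 4-manifolds with nontrivial stable cohomotopy Seiberg--Witten invariants, and normalized Ricci flow, J.\,Geom.\,Anal.\,24, 2014

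\bibitem[BCG1]{BCG1} \textsc{G.Besson, G.Courtois, S.Gallot}, Volume et entropie minimale des espaces localement sym\'etriques, Invent.\,Math.\,103, 1991

\bibitem[BCG2]{BCG2} \textsc{G.Besson, G.Courtois, S.Gallot}, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, Geom.\,Funct.\,Anal.\,5, 1995

\bibitem[CTY]{CTY} \textsc{A.Chau, L.-F.Tam, C.Yu}, Pseudolocality for the Ricci flow and applications, Canad.\,J.\,Math.\,63, 2011

\bibitem[CK]{CK} \textsc{B.Chow, R.Koirala}, The Fisher metric of the Ricci flow heat kernel, arXiv:2608.14478

\bibitem[FZZ]{FZZ} \textsc{F.Fang, Y.Zhang, Z.Zhang}, Non-singular solutions to the normalized Ricci flow equation, Math.\,Ann.\,340, 2008

\bibitem[FIN]{FIN} \textsc{M.Feldman, T.Ilmanen, L.Ni}, Entropy and reduced distance for Ricci expanders, J.\,Geom.\,Anal.\,15, 2005

\bibitem[Gr]{Gr} \textsc{M.Gromov}, Volume and bounded cohomology, Publ.\,Math.\,IH\'ES 56, 1982

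\bibitem[HN]{HN} \textsc{H.-J.Hein, A.Naber}, New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow, Comm.\,Pure Appl.\,Math.\,67, 2014

\bibitem[KL]{KL} \textsc{B.Kleiner, J.Lott}, Notes on Perelman's papers, Geom.\,Topol.\,12, 2008

\bibitem[Ko]{Ko} \textsc{D.Kotschick}, Entropies, volumes, and Einstein metrics. In `Global Differential Geometry', Springer, 2012

\bibitem[LW]{LW} \textsc{P.Li, J.Wang}, Complete manifolds with positive spectrum, II, J.\,Differential Geom.\,62, 2002

\bibitem[MT]{MT} \textsc{R.McCann, P.Topping}, Ricci flow, entropy and optimal transportation, Amer.\,J.\,Math.\,132, 2010

\bibitem[Pe]{Pe} \textsc{G.Perelman}, Ricci flow with surgery on three-manifolds, arXiv:math/0303109

\bibitem[Sa]{Sa} \textsc{A.Sambusetti}, An obstruction to the existence of Einstein metrics on 4-manifolds, Math.\,Ann.\,311, 1998

\bibitem[Sch]{Sch} \textsc{R.Schoen}, Variational theory for the total scalar curvature functional for Riemannian metrics and related topics, Lecture Notes in Math.\,1365, Springer, 1989

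\bibitem[St]{St} \textsc{K.T.Sturm}, Super-Ricci flows for metric measure spaces, J.\,Funct.\,Anal.\,275, 2018; arXiv:1603.02193

\bibitem[Ye]{Ye} \textsc{R.Ye}, Ricci flow, Einstein metrics and space forms, Trans.\,Amer.\,Math.\,Soc.\,338, 1993

\bibitem[Zh]{Zh} \textsc{Q.S.Zhang}, Some gradient estimates for the heat equation on domains and for an equation by Perelman, Int.\,Math.\,Res.\,Not., 2006

\bibitem[ZZ]{ZZ} \textsc{Y.Zhang, Z.Zhang}, A note on the Hitchin--Thorpe inequality and Ricci flow on 4-manifolds, Proc.\,Amer.\,Math.\,Soc.\,140, 2012

\end{thebibliography}
\end{document}
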